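\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=28mm]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\N{\mathbb N}
\def\g{\mathfrak g}\def\h{\mathfrak h}\def\p{\mathfrak p}\def\q{\mathfrak q}
\def\n{\mathfrak n}\def\gl{\mathfrak{gl}}
\def\bP{\mathbf P}\def\bK{\mathbf K}
\def\cN{\mathcal N}\def\cS{\mathcal S}\def\cP{\mathcal P}\def\cI{\mathcal I}
\def\cL{\mathcal L}\def\cO{\mathcal O}\def\cG{\mathcal G}
\def\Hom{\operatorname{Hom}}\def\Sym{\operatorname{Sym}}\def\rk{\operatorname{rk}}
\def\GL{\mathrm{GL}}\def\Gr{\mathrm{Gr}}\def\ev{\mathrm{ev}}\def\odd{\mathrm{odd}}
\newcommand{\sg}[1]{\langle #1\rangle}

\title{Full and higher theta lifts of cohomological representations of $U(p,q)$}
\author{Claude}
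\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Extending a theorem of Li, Cossutta showed that certain cohomological representations of a real unitary group are theta lifts in the stable range. We determine up to isomorphism the full theta lift and all the higher theta lifts of every cohomological unitary representation of $U(p,q)$ to every $U(r,s)$. The main step is to show that derived theta lifting commutes with cohomological induction of arbitrary modules, under a condition on the infinitesimal character alone.
\end{abstract}
\maketitle

\section{Introduction}

Let $p,q,r,s\in\N=\Z_{\geq0}$, and put $n=p+q$, $m=r+s$ and $d=m-n$. The groups $G'=U(p,q)$ and $G=U(r,s)$ form a dual pair. Let $(\g',K')$ and $(\g,K)$ be their complexified Harish-Chandra pairs. Let $\omega$ be the Fock model of the Weil representation, normalized so that its vacuum has weight $(\frac{r-s}2;\frac{s-r}2)$ for $K'$ and $(\frac{p-q}2;\frac{q-p}2)$ for $K$. We allow twists by half-integral powers of the determinant throughout; other normalizations of $\omega$ differ by such twists. For an irreducible representation $\pi$ of $G'$, put
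\[\Theta_l(\pi)=\Theta_l^{r,s}(\pi)=H_l(\g',K';\omega\otimes\pi^\vee).\]
The module $\Theta_0(\pi)$ is the \emph{full lift}. By \cite{Ho2} it is zero or has a unique irreducible quotient, the theta lift of $\pi$. The others are the \emph{higher lifts} \cite{APS}, dual to $\operatorname{Ext}^l(\omega,\pi)$.

A \emph{segment} is a finite set $\Delta=[a,b]=\{a,a+1,\dots,b\}\subset\frac12\Z$. If $|\Delta|=p+q$ and $\Delta$ has centre $\gamma$, let $\sg{\Delta;p,q}$ be the character $\det^\gamma$ of $U(p,q)$. Its infinitesimal character is $\Delta$. With $*$ denoting normalized cohomological induction (\S\ref{ss:ind}), the representations $A_\q(\lambda)$ are the products
\begin{equation}\label{eq:pi}
\pi=\sg{\Delta_1;p_1,q_1}*\dots*\sg{\Delta_h;p_h,q_h}.
\end{equation}
The product is \emph{good} if $\min\Delta_i>\max\Delta_{i+1}$ for all $i$, and \emph{weakly fair} if the centres weakly decrease. Up to twist, the good products are the irreducible unitary representations having cohomology with some finite-dimensional coefficients \cite{VZ}. We write $\pi_{<j}$, $\pi_{\leq j}$, $\pi_{>j}$ for the partial products. A bar indicates that a module for $U(p,q)$ is viewed as one for $U(q,p)$. The starting point of this paper is the following result.

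\begin{theo}[\cite{Li,Co}]\label{th:old}
Let $\sigma=\sg{\Delta_1;r_1,s_1}*\dots*\sg{\Delta_h;r_h,s_h}$ be a good representation of $U(r,s)$, twisted so that $\Delta_j$ has centre $0$. Suppose that $r_is_i=0$ for all $i\neq j$ (Li), or that $\sum_{i\neq j}|\Delta_i|\leq\min(r,s)$ (Cossutta). Then $\sigma$ is the theta lift of $\sigma_{<j}*\bar\sigma_{>j}$.
\end{theo}

The theta lift is also known when $|d|\leq1$ (Paul \cite{Pa}), for characters (Paul and Trapa \cite{PT}), and for tempered representations (Atobe \cite{At} and Ichino \cite{Ic}, the latter using Arthur's multiplicity formula). Less is known about the $\Theta_l$. The full lift of a unitary representation is irreducible in the stable range \cite{LM}. Full lifts of characters were described by Lee and Zhu \cite{LZ} for $r=s$, and Loke's method \cite{Lo} also applies to them. Higher lifts were computed for the trivial representation of $SO(n,1)$ in \cite{BMR}, and for type II pairs under a condition on $L$-factors in \cite{GW}.

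We compute $\Theta_l(\pi)$ for all good $\pi$, all $(r,s)$ and all $l$. The parity of $\omega$ requires $\Delta_i\subset\frac{d+1}2+\Z$, which we assume. Let $J$ be the segment with $|d|$ elements and centre $0$. Call a segment \emph{critical} if it contains both $\frac{|d|+1}2$ and $-\frac{|d|+1}2$. A good product has at most one critical segment. Below, $(r_0,s_0)$ is the pair which makes the total signature equal to $(r,s)$, and a term is zero if $r_0<0$ or $s_0<0$. Our main theorem is as follows.

\begin{theo}\label{th:main}
Let $\pi$ be a good product \eqref{eq:pi}.
\begin{enumerate}
\item Suppose that no segment is critical and $d\geq0$. Choose $j$ so that $\Delta_i$ has centre $\geq0$ for $i\leq j$ and $\leq0$ for $i>j$. Then
\[\Theta_0(\pi)\simeq\pi_{\leq j}*\sg{J;r_0,s_0}*\bar\pi_{>j},\qquad \Theta_l(\pi)=0\quad(l>0),\]
and $\Theta_0(\pi)$ is zero or irreducible and unitary. This also holds for non-zero weakly fair $\pi$.
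\item Suppose that no segment is critical and $d\leq0$. If $J\not\subset\bigcup\Delta_i$, all $\Theta_l(\pi)$ vanish. Otherwise let $\Delta_i^\circ=\Delta_i\cap J$, and let $\Delta_i^+,\Delta_i^-$ be the positive and negative parts of $\Delta_i\setminus J$. Consider the decompositions $(p_i,q_i)=\sum_{\epsilon\in\{+,\circ,-\}}(p_i^\epsilon,q_i^\epsilon)$ in $\N^2$ with $p_i^\epsilon+q_i^\epsilon=|\Delta_i^\epsilon|$ and $\sum_i(p_i^++q_i^-)=r$. Then $\Theta_l(\pi)$ is the direct sum, over these decompositions, of
\[\Big(\mathop{*}_i\sg{\Delta_i^+;p_i^+,q_i^+}\Big)*\Big(\mathop{*}_i\sg{\Delta_i^-;q_i^-,p_i^-}\Big)\otimes H_{l-c}\Big(\prod_i\Gr(p_i^\circ,\C^{p_i^\circ+q_i^\circ}),\C\Big),\]
where $c=\sum_{i\neq i'}p_i^\circ q_{i'}^\circ+\sum_i\big(p_i^\circ(q_i-q_i^\circ)+q_i^\circ(p_i-p_i^\circ)\big)$.
\item Suppose that $\Delta_j$ is critical. Then
\[\Theta_l(\pi)\simeq\pi_{<j}*\Theta_l^{r_0,s_0}(\sg{\Delta_j;p_j,q_j})*\bar\pi_{>j}.\]
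This module has the same length as its middle factor, which is given by Theorem \ref{th:char}.
\end{enumerate}
\end{theo}

To describe the middle factor, let $\chi=\sg{\Delta;p,q}$ with $\Delta$ critical of centre $\gamma$. Put
\[k=\gamma+\tfrac m2,\qquad t=\min(r,s,k,m-k).\]
For $(\alpha,\beta)\in\N^2$ with $\alpha+\beta\leq t$, put
\begin{gather*}
p^\circ=p+\beta-t-|k-s|,\qquad q^\circ=q+\alpha-t-|k-r|,\\
c_{\alpha\beta}=p^\circ|k-r|+q^\circ|k-s|+\max\big(0,(k-r)(s-k)\big).
\end{gather*}
These pairs $(\alpha,\beta)$ index the $K$-orbits on a Grassmannian, and each orbit gives a module $E_{\alpha\beta}$ (\S\ref{ss:grass}). For a partition $\nu$, the notation $\nu\subset p^\circ\times q^\circ$ means that $p^\circ,q^\circ\geq0$ and that $\nu$ has at most $p^\circ$ parts, each at most $q^\circ$.

\begin{theo}\label{th:char}
The module $\Theta_l(\chi)$ is the direct sum of one copy of $E_{\alpha\beta}$ for each triple $(\alpha,\beta,\nu)$ such that:
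\begin{itemize}
\item $\nu\subset p^\circ\times q^\circ$ and $l=c_{\alpha\beta}+2|\nu|$;
\item if $k=s$ and $\alpha>0$, then $\nu_1=q^\circ$;
\item if $k=r$ and $\beta>0$, then $\nu$ has exactly $p^\circ$ non-zero parts.
\end{itemize}
These $E_{\alpha\beta}$ are non-zero and multiplicity free over $K$. They are irreducible if $k\neq r,s$.
\end{theo}

The passage from one segment to several rests on a general statement, which assumes neither unitarity nor a range of positivity. Let $T^{r,s}$ be the derived theta functor (\S\ref{ss:def}), so that $H_l(T^{r,s}\pi)=\Theta_l^{r,s}(\pi)$.

\begin{theo}\label{th:comm}
Let $X_i$ be a module for $U(p_i,q_i)$, $i=0,1,2$, with $\sum(p_i,q_i)=(p,q)$. Suppose that $X_1$ has an infinitesimal character with no entry in $-\frac{d+1}2-\N$, and that $X_2$ has one with no entry in $\frac{d+1}2+\N$. Then, in the derived category,
\[T^{r,s}(X_1*X_0*X_2)\simeq X_1*T^{r_0,s_0}(X_0)*\bar X_2.\]
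\end{theo}

The excluded sets cannot be made smaller, as the pair $(U(1),U(m))$ and the Borel--Weil--Bott theorem show. Theorem \ref{th:main} removes both hypotheses of Theorem \ref{th:old} (Corollary \ref{co:adams}). Its first part contains a local proof of Ichino's formula for limits of discrete series when $m\geq n$. We do not determine the $\Theta_l(\pi)$ for weakly fair products that are not good, when $d<0$ or some segment is critical.

Section \ref{s:rep} defines the representations involved. Section \ref{s:theta} proves Theorem \ref{th:comm}, using a $\theta$-stable analogue of Kudla's filtration \cite{Ku}; analogues for real parabolic subgroups appear in \cite{GX,GW}. Section \ref{s:char} proves Theorem \ref{th:char}. The main theorem and its applications are in Section \ref{s:app}.

\section{Representations $A_\q(\lambda)$ and $E_{\alpha\beta}$}\label{s:rep}

\subsection{Cohomological induction}\label{ss:ind}
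A graded space $V=V^+\oplus V^-$ has signature $(\dim V^+,\dim V^-)$. Put $K(V)=\GL(V^+)\times\GL(V^-)$. A \emph{module for $V$} is a $(\gl(V),K(V))$-module twisted by a half-integral power of $\det V$. We only form products and lifts for which these twists match. Let $e(V,V')$ be the dimension of the space $\Hom(V,V')^\ev$ of even maps. We write $H_l=H^{-l}$, so that $[c]$ raises homological degrees by $c$.

For a morphism of pairs $(\mathfrak a,A)\to(\mathfrak b,B)$ with $A,B$ reductive, let $\bP_{\mathfrak a,A}^{\mathfrak b,B}$ be the total left derived functor of the functor $P$ of \cite[Ch.~II]{KV}. Its special cases are $U(\mathfrak b)\otimes_{U(\mathfrak a)}-$, the derived Bernstein functor, and, for a surjection, the relative homology of the kernel. It is transitive, and $\bP(X)\otimes Y\simeq\bP(X\otimes Y)$ for a complex $Y$ of $(\mathfrak b,B)$-modules.

Let $V=V_1\oplus V_0$ be a graded decomposition and $\bar\q\subset\gl(V)$ the stabilizer of $V_0$. For bounded complexes $X_i$ of modules for $V_i$, put
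\[X_1*X_0=\bP_{\bar\q,K(V_1)\times K(V_0)}^{\gl(V),K(V)}\big(X_1\otimes X_0\otimes\det\Hom(V_0,V_1)^{1/2}\big)[-e(V_1,V_0)].\]
This product is associative. We use the following facts from \cite{KV}; irreducibility in (F2) is special to unitary groups \cite{Tr}.
\begin{itemize}
\item[(F1)] Infinitesimal characters are concatenated by $*$. If $X_1,X_0$ are modules and $X_1$ has an infinitesimal character with an entry $a$, the central element with Harish-Chandra image $\prod_i(x_i-a)$ kills $H_\bullet(X_1*X_0)$.
\item[(F2)] A weakly fair product is concentrated in degree $0$, and is zero or irreducible and unitary. A good product is non-zero.
\item[(F3)] If \eqref{eq:pi} is good, then $Y\mapsto\pi_{<j}*Y*\bar\pi_{>j}$ takes finite length modules whose infinitesimal character has entries in $\Delta_j$ to modules, and irreducible ones to irreducible ones.
\end{itemize}
Let $\iota$ be the automorphism $g\mapsto{}^tg^{-1}$. Then $(X_1*X_0)^\iota\simeq X_0^\iota*X_1^\iota$, and $\pi^\iota\simeq\pi^\vee$ for irreducible $\pi$ \cite{Ad2}.

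\subsection{Orbits on a Grassmannian}\label{ss:grass}
Let $W$ have signature $(r,s)$, and let $\cG$ be the Grassmannian of subspaces $W_0\subset W$ of codimension $k$. Its $K$-orbits are indexed by the pairs $\kappa=(\alpha,\beta)\in\N^2$ with $\alpha+\beta\leq t$:
\[O_\kappa=\{W_0:\ \dim W_0\cap W^-=\alpha+\max(0,s-k),\ \ \dim W_0\cap W^+=\beta+\max(0,r-k)\}.\]
Let $\cS^!_\kappa$ be the $D$-module $H^0j_!\cO$, where $j:O_\kappa\to\cG$, and let $\cS_\kappa$ be its unique simple quotient. Let $\cL$ be the line bundle with fibre $\det(W/W_0)^{k-m+n/2}\otimes\det(W_0)^{k-n/2}$. Put
\[E_\kappa=\Gamma(\cG,\cS^!_\kappa\otimes\cL),\qquad \pi_\kappa=\Gamma(\cG,\cS_\kappa\otimes\cL).\]
Write $(\alpha,\beta)\preceq(\alpha',\beta')$ if $\alpha\leq\alpha'$ and $\beta\leq\beta'$, with $\alpha=\alpha'$ unless $k=s$, and $\beta=\beta'$ unless $k=r$.

\begin{lemm}\label{le:shriek}
The constituents of $\cS_\kappa^!$ are the $\cS_{\kappa'}$ with $\kappa'\succeq\kappa$, each occurring once.
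\end{lemm}
\begin{proof}
The bundle of bases of $W_0$ is open in $\Hom(\C^{m-k},W^+)\times\Hom(\C^{m-k},W^-)$. There $\alpha$ is determined by the rank of the first matrix and $\beta$ by that of the second. So $\cS^!_\kappa$ pulls back to the restriction of an external product of two modules $H^0j_!\cO$ attached to rank strata. Such a module is simple for non-square matrices. For square matrices it has one constituent for each stratum in its support \cite[\S5]{LW}. The two matrices are square when $k=s$ and $k=r$ respectively.
\end{proof}

\section{Archimedean theta correspondence and cohomological induction}\label{s:theta}

\subsection{Definition}\label{ss:def}
Let $W$ be the standard representation of $G$, let $V$ be the \emph{dual} of that of $G'$, and put $M=\Hom(W,V)$. Let $D$ be the Weyl algebra of $M$. For an affine subspace $Y\subset M$, let $\delta_Y$ be the $D$-module direct image of $\cO_Y$. The Fock model is
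\[\omega=\omega_{V,W}=\delta_{M^\ev}\otimes\det M^{-1/2}
=\Sym(M^{\ev*}\oplus M^\odd)\otimes(\det M^\ev)^{-1/2}(\det M^\odd)^{1/2}.\]
From now on $(\g',K')=(\gl(V),K(V))$. This identification twists by $\iota$, and so turns $\pi^\vee$ into $\pi$. Hence $\Theta_l(\pi)=H_l(T\pi)$, where
\[T(X)=T^{r,s}(X)=\bP_{\g\times\g',K\times K'}^{\g,K}(\omega\otimes X).\]
The Fourier transform identifies $\omega_{V^*,W^*}$ with the Fock model of $V$ and of $W$ with its grading reversed. Therefore
\begin{equation}\label{eq:sym}
T^{r,s}(X^\iota)\simeq\big(\overline{T^{s,r}(X)}\big)^\iota.
\end{equation}
Przebinda's theorem \cite{Pr} and Wigner's lemma give one more fact.
\begin{itemize}
\item[(F4)] Let $d\leq0$, and let the module $X$ have an infinitesimal character. Then $T(X)=0$ unless this character is a concatenation $(\Lambda,J)$. In that case $H_\bullet(TX)$ has infinitesimal character $\Lambda$.
\end{itemize}

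We use the equivariant derived categories of $D$-modules \cite{BL}. Restriction to an enveloping algebra maps them to the derived categories of \S\ref{ss:ind}. For reductive groups $A\subset B$, it carries direct image along $B\times_AM\to M$ to the derived Bernstein functor. Indeed both are computed by the relative Lie algebra complex of $(\operatorname{Lie}B,A)$ with values in $\C[B]\otimes-$; see \cite{MP} and \cite[\S4]{Ki}.

\subsection{A filtration}
Let $V=V_1\oplus V_0$, let $\bar\q'$ be the stabilizer of $V_0$, and put
\[\h=\g\times\bar\q',\qquad \bK=K\times K(V_1)\times K(V_0),\qquad M_i=\Hom(W,V_i).\]
The projection $M\to M_1$ is $(\h,\bK)$-equivariant. The $\bK$-orbit of $\xi\in M_1^\ev$ is determined by the signature of $V_a=\operatorname{im}\xi$. Put $W_0=\ker\xi$, choose graded decompositions $V_1=V_a\oplus V_b$ and $W=W_1\oplus W_0$, and identify $W_1$ with $V_a$ by $\xi$. We write $(p_\bullet,q_\bullet)$ and $n_\bullet$ for the signature and dimension of $V_\bullet$, and $(r_0,s_0)$ for the signature of $W_0$.

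The stabilizer $\h_\xi$ contains the ideal $\n=\Hom(V_b,V_a\oplus V_0)\oplus\Hom(V_a,V_0)$, and
\[\h_\xi/\n=\bar\q\times\gl(V_b)\times\gl(V_0),\]
where $\bar\q\subset\g$ is the stabilizer of $W_0$. The stabilizer of $\xi$ in $\bK$ has Levi factor $\bK_\xi=K(V_a)\times K(W_0)\times K(V_b)\times K(V_0)$.

\begin{lemm}\label{le:filt}
Let $X_1$ be a module for $V_1$ and $X_0$ a bounded complex for $V_0$. Then $T(X_1*X_0)$ is an iterated extension of objects $\bigoplus_\xi C_\xi$. Each sum is over the orbits of one rank, and lower ranks are subobjects. Each $C_\xi$ has an exhaustive increasing filtration with quotients
\[\bP_{\h_\xi/\n,\bK_\xi}^{\g,K}(Y_i\otimes X_0)[-e(W_1,W_0)-e(V_b,V_a\oplus V_0\oplus W_0)],\qquad i\in\N.\]
Here $H_\bullet(Y_i)$ is the limit of a spectral sequence starting from
\begin{gather}\label{eq:E2}
\textstyle\bigwedge^\bullet\Hom(V_b,V_0)\otimes H_\bullet(\Hom(V_b,V_a),X_1)\otimes\Sym^i\Hom(W_0,V_b)\otimes\omega_{V_0,W_0}\otimes\varepsilon,\\
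\varepsilon=(\det V_a)^{(m-n_1)/2}(\det V_b)^{(m+n_0)/2}(\det V_0)^{-n_b/2}(\det W_0)^{-n_1/2},\notag
\end{gather}
on which the nilradical of $\bar\q$ acts trivially.
\end{lemm}

\begin{proof}
Put $Z=X_1\otimes X_0\otimes\det\Hom(V_0,V_1)^{1/2}$. By the properties of $\bP$,
\[T(X_1*X_0)=\bP_{\h,\bK}^{\g,K}(\omega\otimes Z)[-e(V_1,V_0)].\]
Filter $\delta_{M^\ev}$ by local cohomology according to the rank in $M_1$. The stratum $\bK\xi\times M_0^\ev$ contributes the direct image of its structure sheaf, shifted by minus its codimension $e(W_0,V_b)$ in $M^\ev$. The space $\bK\times_{\bK_\xi}(\xi\times M_0^\ev)$ is a bundle over this stratum, whose fibres are affine spaces of dimension $e(W_1,W_0)+e(V_a,V_b)$. So the contribution is
\[\bP_{\h,\bK_\xi}^{\h,\bK}(\delta_{\xi\times M_0^\ev})[-e(W_0,V_b)-e(W_1,W_0)-e(V_a,V_b)].\]

The $\GL(W)\times\GL(V_1)$-orbit of $\xi$ has tangent space $\h/\h_\xi$ and normal space $\Hom(W_0,V_b)$. Filter $\delta_{\xi\times M_0^\ev}\otimes\det M^{-1/2}$ by the kernels of the powers of the ideal of the closure of this orbit. These kernels are $(\h,\bK_\xi)$-submodules. In the $i$-th quotient, the vectors killed by the maximal ideal of $\xi$ form the $\h_\xi$-module
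\[\Sym^i\Hom(W_0,V_b)\otimes\det M_1^{1/2}\otimes\omega_{V_0,W}.\]
By the Poincar\'e--Birkhoff--Witt theorem, the quotient is induced from this module. By transitivity of $\bP$, it remains to tensor this module with $Z$ and take $\n$-homology.

The central ideal $\Hom(V_b,V_0)$ of $\n$ acts trivially, and the quotient is $\Hom(V_b,V_a)\times\Hom(V_a,V_0)$. The first factor acts only on $X_1$. The second acts only on $\omega_{V_0,W}$, by translations along the fibres of $M_0\to\Hom(W_0,V_0)$. Its homology is thus the direct image under this projection, namely
\[\omega_{V_0,W_0}\otimes\det\Hom(V_a,V_0)^{1/2}\,[e(V_a,V_0)].\]
This direct image is a simple $D$-module, so $\h_\xi$ acts on it by vector fields on the base plus a character, which is read off from $\bK_\xi$. The Hochschild--Serre spectral sequence now gives \eqref{eq:E2}, and the shifts add up as stated.
\end{proof}

\subsection{Proof of Theorem \ref{th:comm}}
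We allow $X_0$ to be a bounded complex. By \eqref{eq:sym} and associativity, we may then assume that $X_2$ is absent.

Let $n_b>0$. As a module for $\gl(V_b)$, \eqref{eq:E2} is a sum of modules $F\otimes H_\bullet(\Hom(V_b,V_a),X_1)$. Here $F$ is finite-dimensional irreducible, and the coordinates of its weights lie in $\frac{m-n_0}2+\N$. So the entries of its infinitesimal character lie in $\frac{m-n_0-n_b+1}2+\N$. By the Casselman--Osborne theorem, the generalized infinitesimal characters of the other factor have entries $x-\frac{n_a}2$, with $x$ an entry for $X_1$. By Wigner's lemma, the $(\gl(V_b),K(V_b))$-homology vanishes unless some $x$ satisfies
\[-x+\tfrac{n_a}2\in\tfrac{m-n_0-n_b+1}2+\N,\qquad\text{that is,}\quad x\in-\tfrac{d+1}2-\N.\]
This is excluded, so $C_\xi=0$.

An orbit with $n_b=0$ exists exactly when $p_1\leq r$ and $q_1\leq s$, and it is then unique. For this orbit, $Y_i=0$ for $i>0$, and $Y_0$ is the module $X_1\otimes\omega_{V_0,W_0}\otimes\det\Hom(W_0,W_1)^{1/2}$. Hence $C_\xi=X_1*T^{r_0,s_0}(X_0)$. \qed

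\subsection{A segment which ends in $J$}

\begin{prop}\label{pr:cut}
Let $d<0$ and $X_1=\sg{\Delta;p_1,q_1}$, with $\max J\in\Delta$ and $\min\Delta\in J$. Put $f=|\Delta\cap J|$. Let $X_0$ be a module with an infinitesimal character whose concatenation with $\Delta$ is regular and contains $J$. Then $T(X_1*X_0)$ is the direct sum, over the orbits with $n_b=f$, of
\[\sg{\Delta\setminus J;p_a,q_a}*\big(T^{r_0,s_0}(X_0\otimes{\det}^{f/2})\otimes{\det}^{-f/2}\big)\otimes H_\bullet(\Gr(p_b,\C^f),\C)[c],\]
where $c=p_b(q_a+q_0-r_0)+q_b(p_a+p_0-s_0)$.
\end{prop}

\begin{proof}
The first two factors of \eqref{eq:E2} now combine to $\bigwedge^\bullet\Hom(V_b,V_a\oplus V_0)\otimes X_1$. We have $f=\frac{1-d}2-\min\Delta$. So in exterior degree $j$, the identity of $V_b$ acts by
\[i+\big(n_b(n-n_b)-j\big)+n_b(n_b-f).\]
Only the eigenvalue $0$ contributes, and the first two terms are non-negative. Thus $C_\xi=0$ if $n_b>f$.

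If $n_b=f$, only $i=0$ and the top exterior power contribute. They give, in degree $f(n-f)$, the module
\[\sg{\Delta\setminus J;p_a,q_a}\otimes\omega_{V_0,W_0}\otimes(\det V_0)^{f/2}(\det W_0)^{-f/2}\otimes\det\Hom(W_0,W_1)^{1/2},\]
on which $\gl(V_b)$ acts trivially. The homology of $(\gl(V_b),K(V_b))$ is that of $\Gr(p_b,\C^f)$, and $f(n-f)-e(V_b,V_a\oplus V_0\oplus W_0)=c$. So $C_\xi$ is the stated term.

Let $C'$ be the cone of the map from the sum of these terms to $T(X_1*X_0)$. Let $z\in Z(\g)$ have Harish-Chandra image $\prod_{a\in J}\prod_i(x_i-a)$. By (F4) and regularity, $z$ is invertible on the homology of the source and of the target, hence on $H_\bullet(C')$.

On the other hand, $C'$ is built from the $C_\xi$ with $n_b<f$. Remove the factor $\det\Hom(W_0,W_1)^{1/2}$ from \eqref{eq:E2}. By Kostant's theorem, the infinitesimal characters of $\gl(V_a)$ on what remains are subsets of $\Delta$ with $n_a$ elements. They meet $J$, because $n_a>|\Delta\setminus J|$. By (F1), $z$ is locally nilpotent on $H_\bullet(C')$. Therefore $C'=0$.
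\end{proof}

\section{Critical characters}\label{s:char}

We keep the notation of Theorem \ref{th:char}. The segment $\Delta$ is critical exactly when $0<k<n$ and $0<m-k<n$. We have $|k-r|+|k-s|=m-2t$, so $p^\circ+q^\circ=\alpha+\beta-d$. Put
\[\cI=\{(\alpha,\beta)\in\N^2:\ d\leq\alpha+\beta\leq t\}.\]
Write $\g=\mathfrak k\oplus\p^+\oplus\p^-$, with $\p^\pm=W^\pm\otimes W^{\mp*}$.

\subsection{Constituents}
An \emph{equivariant module} will mean a coherent $\GL(V)\times K$-equivariant $D$-module on $M$. The space $M$ is a representation space of a quiver of type $A_3$, so it has finitely many orbits, all with connected stabilizers. Hence equivariant modules have finite length, and the simple ones correspond to the orbits. The orbits of rank $k$ correspond to the $O_\kappa$ under $x\mapsto\ker x$. Let $\cN_\kappa$ be the associated simple modules. Define the exact functor
\[\Phi(\cN)=(\cN\otimes\det M^{-1/2}\otimes\chi)^{\GL(V)}=(\cN\otimes\det V^{k-m})^{\GL(V)}\otimes\det W^{n/2}.\]
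It does not depend on the grading of $V$. The algebra $D^{\GL(V)}$ is the image of $U(\g)$ \cite{Ho1}, so $\Phi$ takes a simple module to an irreducible module or to zero. By transitivity of $\bP$,
\[\Theta_l(\chi)=\Phi(\mathcal H_l),\]
where $\mathcal H_l$ is the $l$-th homology of the direct image of $\cO$ under $\GL(V)\times_{K'}M^\ev\to M$.

\begin{lemm}\label{le:supp}
If $\cN$ is supported in rank $<k$, then $\Phi(\cN)=0$. If $\cN$ is supported in rank $\leq k$ and corresponds on the stratum of rank $k$ to the $D$-module $\cS$ on $\cG$, then $\Phi(\cN)=\Gamma(\cG,\cS\otimes\cL)$.
\end{lemm}
\begin{proof}
Suppose that $\cN$ is supported in rank $\leq k'\leq k$. On the open set of rank $\geq k'$, it is the direct image of the pull-back of a $D$-module $\cS'$ on a Grassmannian. Its filtration by normal order has quotients $\cS'\otimes\det N\otimes\Sym^iN$, where $N_x=\Hom(\ker x,\operatorname{coker}x)$.

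The scalars on a complement of $\operatorname{im}x$ fix $x$. They act on $\det N_x\otimes\Sym^iN_x\otimes\det V^{k-m}$ with weight $i+(n-k')(k-k')$. If $k'<k$, every element of $\Phi(\cN)$ therefore vanishes on this open set, and the first claim follows by induction on $k'$. Consequently, for $k'=k$, we may compute $\Phi(\cN)$ on the open set. Only $i=0$ contributes, and $\det N\otimes\det V^{k-m}\otimes\det W^{n/2}$ descends to $\cL$.
\end{proof}

\begin{lemm}\label{le:simple}
Let $\cN$ be simple with $\Phi(\cN)\neq0$. Then $\cN=\cN_{\alpha\beta}$ with $(\alpha,\beta)\in\cI$, and $\Phi(\cN)=\pi_{\alpha\beta}$. The minors of size $\alpha+1$ in $\Sym\p^+$ and those of size $\beta+1$ in $\Sym\p^-$ act locally nilpotently on it.
\end{lemm}
\begin{proof}
Let $\cN$ have support $\bar O$, and let $C\subset M\times M^*$ be the closure of the conormal bundle of $O$. Its points are pairs $(x,y)$ with $y\in\Hom(V,W)$, $xy=0$ and $yx$ odd.

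Let $M'$ be obtained from $M$ by dualizing one or both summands $\Hom(W^\pm,V)$. We argue as in \cite{EM}. The variety $C$ is also the closed conormal bundle of an orbit $O^*\subset M'$. The Fourier transform of $\cN$ on $M'$ is simple, and so is attached to an orbit $\hat O$. It has the same characteristic variety as $\cN$, because on each weight space for the centre of $K$ the two order filtrations differ by a shift. Hence $O^*$ lies in the closure of $\hat O$. The maps $O\mapsto O^*$ and $O\mapsto\hat O$ are bijections between the same finite sets, so $O^*=\hat O$. Thus the support of the transform is the closure of the projection of $C$.

By Lemma \ref{le:supp}, $\rk x\geq k$ generically on $C$. The same lemma for $(V^*,W^*,m-k)$, applied to the full Fourier transform, gives $\rk y\geq m-k$. As $xy=0$, both are equalities. So $\cN=\cN_{\alpha\beta}$ for some $(\alpha,\beta)$, and generically $\operatorname{im}y=\ker x=W_0$.

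The component $W^+\to W^-$ of $yx$ has image in $W_0\cap W^-$. It kills the projection of $W_0$ to $W^+$, whose codimension is $\dim(W_0\cap W^-)+k-s$. So its rank is at most $\alpha$. Likewise the other component has rank at most $\beta$. Hence $m-k=\rk y\leq n-k+\alpha+\beta$, which says that $(\alpha,\beta)\in\cI$.

On $M'=\Hom(W^+,V)\oplus\Hom(V,W^-)$, the space $\p^+$ acts by the entries of the composite $W^+\to W^-$. Its minors of size $\alpha+1$ vanish on the support, so they are locally nilpotent. The case of $\p^-$ is symmetric.
\end{proof}

For a $K$-type $\tau$, the functor $\cN\mapsto\Hom_K(\tau,\Phi\cN)$ is represented by a projective equivariant module $\cP_\tau$. It is obtained by inducing an irreducible representation of $\GL(V)\times K$ from $U(\g'\times\mathfrak k)$ to $D$. The module $\Phi(\cP_\tau)$ is generated by $\tau$. The proof of the next lemma uses a see-saw argument (compare \cite{LMT}) and adapts an idea from \cite{LW}.

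\begin{lemm}\label{le:proj}
Each $K$-type occurs at most once in $\bigoplus_{\kappa\in\cI}\pi_\kappa$, and each $\Phi(\cP_\tau)$ is multiplicity free over $K$.
\end{lemm}
\begin{proof}
The endomorphisms of $\cP_\tau$ come from $D^{\GL(V)\times K}$. By \cite{Ho1}, this algebra is the image of $(U(\g')\otimes U(\g'))^{\GL(V)}$, the two factors acting on $\Hom(W^\pm,V)$. The diagonal $\g'$ acts on the generating subspace of $\cP_\tau$ by a character. So the algebra acts there through $Z(\g')\otimes1$, hence through $Z(\gl(W^+))$, hence by scalars. Thus $\cP_\tau$ is zero or the projective cover of one simple module. This proves the first claim.

For the second, we show that a simple module $\cN_\kappa$ with $\pi_\kappa\neq0$ occurs at most once in $\cP_\tau$. Let $C$ be as in the previous proof, and let $B\subset K$ be a Borel subgroup. The map $(x,y)\mapsto(\ker x,yx)$ sends the open set $\{\operatorname{im}y=\ker x\in O_\kappa\}$ of $C$ dominantly to the conormal bundle of $O_\kappa$. Its non-empty fibres are $\GL(V)$-orbits. Indeed, once $x$ and $yx$ are fixed, what remains up to the stabilizer of $x$ is a surjection $\operatorname{coker}x\to W_0/\operatorname{im}yx$.

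The variety $\cG$ is $K$-spherical, so the conormal bundles of its orbits are $K$-spherical by Panyushev's theorem \cite{Pan}. Hence $\GL(V)\times B$ has a dense orbit in $C$. Along this orbit its moment map has rank $\dim M$, so the zero scheme of that map is generically reduced along $C$. Now $\cP_\tau$ is generated by an eigenvector of $\GL(V)\times B$, so its associated graded module is a quotient of the coordinate ring of this scheme. Thus $C$ occurs at most once in the characteristic cycle of $\cP_\tau$.
\end{proof}

If $t<d$, then $\cI$ is empty and both sides of Theorem \ref{th:char} vanish. We now assume $t\geq d$, which implies $r,s\leq n$.

\subsection{Types}
We have $\omega=\omega_{V,W^+}\otimes\omega_{V,W^-}$. The subalgebra $\p_1=\Hom(V^+,V^-)$ acts on the first factor by multiplications and on the second by differentiations. For $\p_2=\Hom(V^-,V^+)$ the roles are reversed. Define
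\[u_1=\tfrac{r-n+1}2,\quad v_1=-u_1,\qquad u_2=u_1+k-r,\quad v_2=v_1+k-s,\qquad I_i=[u_i,v_i].\]
So $I_1$ has $n-r$ elements and centre $0$, while $I_2$ has $n-s$ elements and centre $\gamma$. To partitions $\lambda,\mu$ with at most $p$ and $q$ parts we attach
\begin{gather*}
P=\{u_1+\lambda_i+p-i\}_{1\leq i\leq p},\qquad Q=\{v_1-\mu_j-q+j\}_{1\leq j\leq q},\\
F_{P,Q}=S_\lambda(V^{+*})(\det V^+)^{-r/2}\otimes S_\mu(V^-)(\det V^-)^{r/2}.
\end{gather*}
Let $F_R$ denote the irreducible finite-dimensional module with infinitesimal character $R$. Sums and differences of sets are taken as multisets.

\begin{prop}[\cite{KaV,En}]\label{pr:En}
The space $H_l(\p_1,\omega_{V,W^+})$ is the sum of the $F_{P,Q}\otimes F_{P+Q-I_1}(W^+)$, over the pairs with $I_1\subset P\cup Q$ and
\[l=\#\{(a,b)\in I_1\times I_1:\ a\in P\setminus Q,\ b\in Q\setminus P,\ a>b\}.\]
The isotypic components of these types in $\bigwedge^\bullet\p_1\otimes\omega_{V,W^+}$ consist of cycles and inject into the homology.
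\end{prop}

We indicate how this is read off from the references. By \cite{KaV}, the pairs with $l=0$ index the unitary lowest weight modules in $\omega_{V,W^+}$. Enright \cite{En} computes their homology by Kostant's formula for a reflection subgroup of the Weyl group. Here that subgroup is generated by the transpositions of $a\in P\setminus Q$ and $b\in Q\setminus P$ with $a<b$. So it redistributes $I_1\setminus(P\cap Q)$ between $P$ and $Q$ in all possible ways. The last assertion holds because Kostant's Laplacian acts on $F_{P,Q}\otimes F_R$ by a multiple of $\sum_{P+Q}a^2-\sum_{R+I_1}a^2$.

Put $u=\max(u_1,u_2)$ and $v=\min(v_1,v_2)$, so that $v-u+1=t-d\geq0$. The symmetric difference $I_1\triangle I_2$ consists of the $|k-r|$ points just below $u$ and the $|k-s|$ points just above $v$. A \emph{configuration} is a set $\Sigma\subset u_1+\Z$ with $t$ elements, disjoint from $I_1\triangle I_2$. It has \emph{class} $(\alpha,\beta)$ if $\alpha$ of its elements are $>v$ and $\beta$ are $<u$. The classes which occur are exactly the elements of $\cI$. Put
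\[\tau_\Sigma=F_{R_1}(W^+)\otimes F_{R_2}(W^{-*}),\qquad R_1=\Sigma\cup(I_2\setminus I_1),\quad R_2=\{a-\gamma:\ a\in\Sigma\cup(I_1\setminus I_2)\}.\]

\begin{prop}\label{pr:types}
Every $K$-type of $\Theta_l(\chi)$ is some $\tau_\Sigma$. If $\Sigma$ has class $(\alpha,\beta)$, the multiplicity of $\tau_\Sigma$ is the number of $\nu\subset p^\circ\times q^\circ$ with $l=c_{\alpha\beta}+2|\nu|$.
\end{prop}
\begin{proof}
As in \cite{BMR}, filter the complex $(\bigwedge^\bullet(\p_1\oplus\p_2)\otimes\omega\otimes\chi)^{K'}$ by polynomial degree plus twice exterior degree. The filtration is exhaustive and bounded below. The first page is
\[\big(H_\bullet(\p_1,\omega_{V,W^+})\otimes H_\bullet(\p_2,\omega_{V,W^-})\otimes\chi\big)^{K'}.\]
Apply Proposition \ref{pr:En} to $(V,W^+)$ and to $(V^*,W^{-*})$. Invariance under $K'$ forces the first pair $(P,Q)$ to be the translate of the second by $\gamma$. We obtain one $K$-type for each $(P,Q)$ with $P\subset u+\N$, $Q\subset v-\N$ and $P\cup Q\supset I_1\cup I_2$. It is $\tau_\Sigma$, where $\Sigma=P+Q-(I_1\cup I_2)$.

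Fix $\Sigma$. The points of $\Sigma\cap[u,v]$ lie in both $P$ and $Q$. The points of $\Sigma\cup(I_1\triangle I_2)$ above $v$ lie in $P$, and those below $u$ lie in $Q$. It remains to give $p^\circ$ points of $[u,v]\setminus\Sigma$ to $P$ and the other $q^\circ$ to $Q$. Among these points, let $\nu_i$ count those of $Q$ lying below the $i$-th largest one of $P$. This identifies the choices with the $\nu\subset p^\circ\times q^\circ$.

The degree counts the pairs $a>b$ of Proposition \ref{pr:En}, once for each $I_i$ containing both. Pairs inside $[u,v]$ give $2|\nu|$. Pairs with exactly one point in $[u,v]$ give $p^\circ|k-r|+q^\circ|k-s|$. The remaining pairs give $|k-r||k-s|$ if one $I_i$ contains the other, and $0$ otherwise. So the degree is $c_{\alpha\beta}+2|\nu|$. Its parity depends only on $\Sigma$, so the spectral sequence degenerates.
\end{proof}

\begin{prop}\label{pr:spec}
For $\kappa\in\cI$, the module $\pi_\kappa$ is irreducible, and its $K$-types are the $\tau_\Sigma$ with $\Sigma$ of class $\kappa$.
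\end{prop}
\begin{proof}
Vary $(p,q)$, keeping $\Delta$ fixed. This changes neither $\Phi$ nor the $\tau_\Sigma$. By Proposition \ref{pr:types}, a type of class $(\alpha,\beta)$ occurs in $\Theta_\bullet(\chi)$ exactly when
\[t+|k-s|-\beta\leq p\leq n-t-|k-r|+\alpha.\]
This is a non-empty subinterval of $[0,n]$, and it determines $(\alpha,\beta)$. By Lemmas \ref{le:simple} and \ref{le:proj}, each $\tau_\Sigma$ therefore lies in a unique $\pi_\kappa$. All types of this $\pi_\kappa$ occur for the same values of $p$, so they have the same class. Counting now shows that there is a permutation $w$ of $\cI$ such that the types of $\pi_\kappa$ are exactly those of class $w(\kappa)$.

By Lemma \ref{le:simple}, $\pi_{\alpha\beta}$ is, over $K$, a quotient of $\Sym\p^-\otimes(\Sym\p^+/\mathfrak a)\otimes F$. Here $F$ is finite-dimensional and $\mathfrak a$ is a power of the ideal of minors of size $\alpha+1$. So the $(\alpha+1)$-th largest element of $R_1$ is bounded above on the types of $\pi_{\alpha\beta}$. Likewise the $(\beta+1)$-th smallest is bounded below. Hence $w(\kappa)\leq\kappa$ in both coordinates for all $\kappa$, and $w$ is the identity.
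\end{proof}

\subsection{Extensions}
Fix $l$, put $H=\Theta_l(\chi)$, and let $H[\Sigma]$ be the space of highest weight vectors of type $\tau_\Sigma$. By the proof of Proposition \ref{pr:types}, it is filtered, and its associated graded space has a basis $e_{\Sigma,\nu}$. Let $\delta_j^\pm\in\Sym^j\p^\pm$ be the minor of size $j$ which is a highest weight vector.

\begin{lemm}\label{le:mult}
Let $k=s$, and let $\Sigma$ have class $(\alpha,\beta)$ with $v\in\Sigma\cap[u,v]$. Raise its $\alpha+1$ largest elements by $1$ to obtain $\Sigma'$, of class $(\alpha+1,\beta)$. Then $\delta^+_{\alpha+1}:H[\Sigma]\to H[\Sigma']$ is injective, and its graded map sends $e_{\Sigma,\nu}$ to a non-zero multiple of $e_{\Sigma',\nu}$. If $k=r$ and $u\in\Sigma\cap[u,v]$, the same holds for $\delta^-_{\beta+1}$, which lowers the $\beta+1$ smallest elements.
\end{lemm}
\begin{proof}
Put $j=\alpha+1$, and let $(P,Q)$ correspond to $(\Sigma,\nu)$. The $j$ largest elements of $P$, of $R_1$ and of $\Sigma$ coincide. Raising them in $P$ gives the pair $(P',Q)$ corresponding to $(\Sigma',\nu)$.

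By the Cauchy--Binet formula, $\delta_j^+$ acts on the graded complex by multiplication by $\sum_Ix_I\otimes y_I$. Here the minors $x_I$ in the first Fock space span $\bigwedge^jV^{+*}$, and the minors $y_I$ in the second form the dual basis. Multiply a highest weight cycle of type $(P,Q)$ by the highest weight vector among the $x_I$. The product is a non-zero highest weight chain of type $(P',Q)$. By the last assertion of Proposition \ref{pr:En}, it is non-zero in homology.

So the map from $\bigwedge^jV^{+*}\otimes F_{P,Q}$ to homology is non-zero on $F_{P',Q}$. It kills the other constituents, since $Q$ and the $\GL(W^+)$-type determine $P'$. The same holds in the second factor, with dual $K'$-types. Hence the $K'$-invariant tensor $e_{\Sigma,\nu}$ goes to a non-zero multiple of $e_{\Sigma',\nu}$. The case of $\delta^-$ is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:char}]
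Let $\kappa\in\cI$, and let $\tau$ be a type of class $\kappa$. Let $\cN_\kappa^!$ be the module $H^0j_!\cO$ of the corresponding orbit in $M$. Its only simple quotient is $\cN_\kappa$, so it is a quotient of $\cP_\tau$. By Lemma \ref{le:supp}, $E_\kappa=\Phi(\cN_\kappa^!)$ is a quotient of $\Phi(\cP_\tau)$. By Lemma \ref{le:shriek}, its constituents are the $\pi_{\kappa'}$ with $\kappa'\succeq\kappa$. This proves the last assertions of the theorem.

\emph{Step 1: a highest weight vector of class $\kappa$ in $H$ generates a quotient of $E_\kappa$.} The submodule $Y$ it generates is a quotient of some $\Phi(\cP_\tau)$. So $Y$ is multiplicity free, and $\pi_\kappa$ is its only irreducible quotient.

Suppose that $k=s$ and that $Y$ has the constituent $\pi_{\kappa-(1,0)}$. Choose $\Sigma$ of that class with $v\in\Sigma\cap[u,v]$, and a non-zero vector in $Y\cap H[\Sigma]$. This vector generates a proper submodule of $Y$, which has $\pi_\kappa$ as a constituent by Lemma \ref{le:mult}. Then $\pi_\kappa$ occurs twice in $Y$, a contradiction. Similarly, if $k=r$, then $\pi_{\kappa-(0,1)}$ does not occur in $Y$.

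If $\tau_{\Sigma'}$ occurs in $\p^\pm\otimes\tau_\Sigma$, then $\Sigma'$ is obtained by moving one element of $\Sigma$ by one step. Such a move changes the class only by $\pm(1,0)$ with $k=s$, or by $\pm(0,1)$ with $k=r$. (If $k=r=s$, the segment $[u,v]$ has $n-k>0$ elements, so it cannot be jumped.) We have just excluded the negative changes. So the types of classes $\kappa'\succeq\kappa$ span a submodule of $H$, and this submodule contains $Y$. A quotient of $\Phi(\cP_\tau)$ is determined by its $K$-types, so $Y$ is a quotient of $E_\kappa$.

\emph{Step 2: generators.} Let $g_\kappa$ be the number of triples $(\alpha,\beta,\nu)$ of the theorem with $(\alpha,\beta)=\kappa$. For each $\kappa$ with $p^\circ,q^\circ\geq0$, choose $\Sigma_\kappa$ of class $\kappa$ such that:
\begin{itemize}
\item if $k=s$ and $\alpha,q^\circ>0$, then $v+1\in\Sigma_\kappa$ and $v\notin\Sigma_\kappa$;
\item if $k=r$ and $\beta,p^\circ>0$, then $u-1\in\Sigma_\kappa$ and $u\notin\Sigma_\kappa$.
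\end{itemize}
This is possible because $[u,v]\setminus\Sigma_\kappa$ has $p^\circ+q^\circ$ elements. In the first case, Lemma \ref{le:mult} produces all $e_{\Sigma_\kappa,\nu}$ with $\nu_1<q^\circ$ from the class $\kappa-(1,0)$. In the second, it produces those with $\nu_{p^\circ}=0$ from the class $\kappa-(0,1)$. So $H[\Sigma_\kappa]$ is spanned by $g_\kappa$ vectors modulo the submodule generated by these lower classes. By induction on $\alpha+\beta$, the quotient of $H$ by the submodule generated by all the chosen vectors has no constituent $\pi_\kappa$, so it is zero. Step 1 now gives a surjection $\bigoplus_\kappa E_\kappa^{\oplus g_\kappa}\to H$.

\emph{Step 3: lengths.} By Propositions \ref{pr:types} and \ref{pr:spec}, the length of $H$ is the number of triples satisfying the first condition of the theorem. Given such a triple, lower $\alpha$ if $k=s$, and $\beta$ if $k=r$, as far as possible while keeping $\nu\subset p^\circ\times q^\circ$. This leaves $c_{\alpha\beta}$ unchanged, and gives the unique triple below it for $\preceq$, with the same $\nu$, which satisfies all three conditions. So the two sides of the surjection have the same length.
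\end{proof}

\section{Proof of the main theorem and applications}\label{s:app}

\subsection{Proof of Theorem \ref{th:main}}
(1) A non-critical segment with centre $\geq0$ does not meet $-\frac{d+1}2-\N$, and one with centre $\leq0$ does not meet $\frac{d+1}2+\N$. Apply Theorem \ref{th:comm} with $X_1=\pi_{\leq j}$, $X_2=\pi_{>j}$ and $V_0=0$. Then $T^{r_0,s_0}(\C)$ is the trivial character $\sg{J;r_0,s_0}$. The resulting product is weakly fair, and we conclude by (F2).

(2) The vanishing is (F4). For the formula we use induction on $h$, the case $h=0$ being trivial. All products in the formula are good, so they are modules by (F2). If $\Delta_1=\Delta_1^+$ or $\Delta_h=\Delta_h^-$, remove that factor by Theorem \ref{th:comm}. Otherwise $d<0$, $\max J\in\Delta_1$ and $\min J\in\Delta_h$.

If $\min\Delta_1\in J$, apply Proposition \ref{pr:cut}. For the smaller pair, $J$ is replaced by the translate of $J\setminus\Delta_1$ by $f/2$, and no segment is critical. So the induction hypothesis applies. Its terms satisfy $q_0-r_0=\sum_{i>1}q_i^\circ$ and $p_0-s_0=\sum_{i>1}p_i^\circ$. Hence the shift in Proposition \ref{pr:cut} is the sum of the terms of $c$ which involve the index $1$.

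If $\min\Delta_1\notin J$, then $h=1$, and $\max\Delta_1=\max J$ because $\Delta_1$ is not critical. This case reduces to the previous one by \eqref{eq:sym}.

(3) The segments before $\Delta_j$ lie above $\frac{|d|+1}2$, and those after it lie below $-\frac{|d|+1}2$. So Theorem \ref{th:comm} applies with $X_0=\sg{\Delta_j;p_j,q_j}$. The infinitesimal character of the $E_\kappa$, read off from $\cL$, has its entries in $\Delta_j$. We conclude by (F3). \qed

\subsection{Applications}

\begin{coro}\label{co:adams}
Let $\sigma=\sg{\Delta_1;r_1,s_1}*\dots*\sg{\Delta_h;r_h,s_h}$ be any good representation of $U(r,s)$ and $j$ any index. Twist $\sigma$ so that $\Delta_j$ has centre $0$, and put $\pi=\sigma_{<j}*\bar\sigma_{>j}$. Then $\Theta_0(\pi)=\sigma$, and $\Theta_l(\pi)=0$ for $l>0$. In the opposite direction,
\[\Theta_l(\sigma)=\pi\otimes H_l(\Gr(r_j,\C^{r_j+s_j}),\C).\]
\end{coro}
\begin{proof}
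Here $J=\Delta_j$ and no segment is critical. Apply parts (1) and (2) of Theorem \ref{th:main}.
\end{proof}

As the signatures vary, the good products with given segments form an Adams--Johnson packet. So the packet of $\sigma$ consists exactly of the non-zero lifts of the members of the packets of the $U(p,q)$ with segments $(\Delta_i)_{i\neq j}$. These are the conjectures of Adams \cite{Ad1} for the parameters considered in \cite{Co}, without the stable range hypothesis.

\begin{coro}
Let $\pi$ be good. If no segment is critical, then $\Theta_0(\pi)$ is zero or irreducible. If $\Delta_j$ is critical, use the notation of Theorem \ref{th:char} for the middle factor, and put
\[\alpha=\max(0,t+|k-r|-q),\qquad\beta=\max(0,t+|k-s|-p),\qquad N=t-\alpha-\beta.\]
Then $\Theta_0(\pi)\neq0$ if and only if $N\geq0$ and $c_{\alpha\beta}=0$. In that case the theta lift of $\pi$ is $\pi_{<j}*\pi_{\alpha\beta}*\bar\pi_{>j}$. The length of $\Theta_0(\pi)$ is $1$, $N+1$ or $\binom{N+2}2$, according as $k$ equals neither, one or both of $r$ and $s$.
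\end{coro}
\begin{proof}
Without a critical segment, $\Theta_0(\pi)$ is semisimple by Theorem \ref{th:main}, and Howe's theorem applies. In Theorem \ref{th:char}, $l=0$ forces $\nu=\emptyset$ and $c_{\alpha\beta}=0$. It also forces $\alpha$ and $\beta$ to be the least values with $q^\circ,p^\circ\geq0$. The length is given by Lemma \ref{le:shriek}.
\end{proof}

For example, let $\pi=\sg{\{\frac32\};1,0}*\sg{\{-\frac12,\frac12\};1,1}$, a non-tempered cohomological representation of $U(2,1)$. Its full lift to $U(2,1)$ has length $3$. Its full lifts to $U(3,0)$ and $U(1,2)$ vanish, but in both cases $\Theta_1(\pi)$ is irreducible.

\begin{thebibliography}{BMR}
\bibitem[Ad1]{Ad1} J. Adams, \emph{$L$-functoriality for dual pairs}, Ast\'erisque 171--172 (1989).
\bibitem[Ad2]{Ad2} J. Adams, \emph{The real Chevalley involution}, Compos. Math. 150 (2014).
\bibitem[APS]{APS} J. Adams, D. Prasad, G. Savin, \emph{Euler--Poincar\'e characteristic for the oscillator representation}, Progr. Math. 323 (2017).
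\bibitem[At]{At} H. Atobe, \emph{On the non-vanishing of theta liftings of tempered representations of $U(p,q)$}, arXiv:1610.07794.
\bibitem[BMR]{BMR} N. Bergeron, J. Millson, J. Ralston, \emph{The relative Lie algebra cohomology of the Weil representation of $SO(n,1)$}, arXiv:1411.4063.
\bibitem[BL]{BL} J. Bernstein, V. Lunts, \emph{Localization for derived categories of $(\g,K)$-modules}, J. Amer. Math. Soc. 8 (1995).
\bibitem[Co]{Co} M. Cossutta, \emph{Theta lifting for some cohomologicaly induced representations}, arXiv:0909.3360.
\bibitem[En]{En} T. Enright, \emph{Analogues of Kostant's $\mathfrak u$-cohomology formulas for unitary highest weight modules}, J. Reine Angew. Math. 392 (1988).
\bibitem[EM]{EM} S. Evens, I. Mirkovi\'c, \emph{Fourier transform and the Iwahori--Matsumoto involution}, Duke Math. J. 86 (1997).
\bibitem[GW]{GW} Z. Geng, K. Wu, \emph{Archimedean homological theta lifting for type II dual pairs}, arXiv:2612.50489.
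\bibitem[GX]{GX} Z. Geng, H. Xue, \emph{Casselman--Wallach property for homological theta lifting}, arXiv:2601.14832.
\bibitem[Ho1]{Ho1} R. Howe, \emph{Remarks on classical invariant theory}, Trans. Amer. Math. Soc. 313 (1989).
\bibitem[Ho2]{Ho2} R. Howe, \emph{Transcending classical invariant theory}, J. Amer. Math. Soc. 2 (1989).
\bibitem[Ic]{Ic} A. Ichino, \emph{Theta lifting for tempered representations of real unitary groups}, arXiv:2008.06174.
\bibitem[KaV]{KaV} M. Kashiwara, M. Vergne, \emph{On the Segal--Shale--Weil representations and harmonic polynomials}, Invent. Math. 44 (1978).
\bibitem[Ki]{Ki} S. Kitchen, \emph{Cohomology of standard modules on partial flag varieties}, arXiv:1101.3024.
\bibitem[KV]{KV} A. Knapp, D. Vogan, \emph{Cohomological induction and unitary representations}, Princeton Univ. Press, 1995.
\bibitem[Ku]{Ku} S. Kudla, \emph{On the local theta-correspondence}, Invent. Math. 83 (1986).
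\bibitem[LZ]{LZ} S. T. Lee, C.-B. Zhu, \emph{Degenerate principal series and local theta correspondence}, Trans. Amer. Math. Soc. 350 (1998).
\bibitem[Li]{Li} J.-S. Li, \emph{Theta lifting for unitary representations with non-zero cohomology}, Duke Math. J. 61 (1990).
\bibitem[Lo]{Lo} H. Y. Loke, \emph{Howe quotients of unitary characters and unitary lowest weight modules}, Represent. Theory 10 (2006).
\bibitem[LM]{LM} H. Y. Loke, J.-J. Ma, \emph{Invariants and $K$-spectrums of local theta lifts}, arXiv:1302.1031.
\bibitem[LMT]{LMT} H. Y. Loke, J.-J. Ma, U-L. Tang, \emph{Transfers of $K$-types on local theta lifts of characters and unitary lowest weight modules}, arXiv:1207.6454.
\bibitem[LW]{LW} A. L\H{o}rincz, U. Walther, \emph{On categories of equivariant $D$-modules}, arXiv:1806.02428.
\bibitem[MP]{MP} D. Mili\v{c}i\'c, P. Pand\v{z}i\'c, \emph{Equivariant derived categories, Zuckerman functors and localization}, Progr. Math. 158 (1998).
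\bibitem[Pan]{Pan} D. Panyushev, \emph{On the conormal bundle of a $G$-stable subvariety}, Manuscripta Math. 99 (1999).
\bibitem[Pa]{Pa} A. Paul, \emph{Howe correspondence for real unitary groups}, J. Funct. Anal. 159 (1998); II, Proc. Amer. Math. Soc. 128 (2000).
\bibitem[PT]{PT} A. Paul, P. Trapa, \emph{One-dimensional representations of $U(p,q)$ and the Howe correspondence}, J. Funct. Anal. 195 (2002).
\bibitem[Pr]{Pr} T. Przebinda, \emph{The duality correspondence of infinitesimal characters}, Colloq. Math. 70 (1996).
\bibitem[Tr]{Tr} P. Trapa, \emph{Annihilators and associated varieties of $A_\q(\lambda)$ modules for $U(p,q)$}, Compositio Math. 129 (2001).
\bibitem[VZ]{VZ} D. Vogan, G. Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compositio Math. 53 (1984).
\end{thebibliography}
\end{document}
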